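\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Schauder estimates of all orders on polyhedral spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove interior Schauder estimates of every positive order on every polyhedral space. This extends an estimate of Gui and Yin, which concerns a single cone factor and excludes a discrete set of orders, to singularities of arbitrary depth and to variable coefficients. The second derivatives that can be estimated are determined by a necessary and sufficient condition in codimension two. We also treat fully nonlinear equations, and deduce that K\"ahler--Einstein metrics with cone singularities along a simple normal crossing divisor have complete asymptotic expansions at the crossings.
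\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper, we study the interior Schauder theory of a {\bf polyhedral space}. By this we mean a locally finite complex $X$ of Euclidean simplices, of dimension $n\ge2$, in which each simplex lies in an $n$-simplex, each $(n-1)$-simplex lies in exactly two, and the links of the smaller simplices are connected. The metric $g$ is smooth and flat on an open set $X^\circ$ whose complement has codimension at least two. The example to keep in mind is the normal crossing model of conical K\"ahler geometry,
\begin{equation}\label{eqn:product}
X=\C_{\beta_1}\times\cdots\times\C_{\beta_m}\times\R^{n-2m},\qquad g=\sum_{i=1}^m|z_i|^{2\beta_i-2}|dz_i|^2+d\xi^2 ,
\end{equation}
where $\C_\beta$ is the cone of angle $2\pi\beta\neq2\pi$. We write $\rho_i=|z_i|^{\beta_i}/\beta_i$ and $\theta_i=\arg z_i$.

For $m=1$ and $\beta<1$, Donaldson \cite{Don} proved a $C^{2,\alpha}$ estimate, which controls the complex Hessian although the real Hessian may be unbounded. It was extended to all $m$, with $\beta_i<1$, by Guo and Song \cite{GS} and by de Borbon and Edwards \cite{dBE}. Recently, Edelen and Li \cite{EL} proved a $C^{2,\alpha}$ estimate for the Neumann problem on polyhedral domains with non-obtuse dihedral angles. For general stratified spaces, see the H\"older estimates of Akutagawa, Carron and Mazzeo \cite{ACM}.

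Beyond the second order, Gui and Yin \cite{GY} treated $m=1$ and any $\beta>0$. They defined spaces $\mathcal U^q$ by uniformly bounded expansions, and showed that $\triangle u\in\mathcal U^q$ implies $u\in\mathcal U^{q+2}$ if $q,q+2\notin\mathcal D=\{j+k/\beta: j,k=0,1,\dots\}$. Expansions for linear problems at corners have a long history; see Dauge \cite{Dau} and, for cone-manifolds of depth two, Mazzeo and Montcouquiol \cite{MM}. Complete expansions of conical K\"ahler--Einstein metrics along a smooth divisor are due to Jeffres, Mazzeo and Rubinstein \cite{JMR} and to Yin and Zheng \cite{YZ}. Results for normal crossings were announced in \cite{MR}, but we know of no proof of a complete expansion at a crossing.

Our purpose is to extend the theorem of \cite{GY} to all polyhedral spaces, all orders and variable coefficients. The explicit polynomials used there are no longer available: already for $m=2$, the equation $\triangle u=\rho_1^a\rho_2^b$ has in general no solution that is a finite sum of products of powers. We therefore allow arbitrary angular parts, and obtain their regularity by induction on the codimension of the singular point. We also let the approximating polynomial depend on the scale, as in the Zygmund class, which removes the exceptional orders. The resulting spaces $\cZ^q$ are given in Definition \ref{defn:big}. Near a regular point, $\cZ^{k+\alpha}$ is the usual $C^{k,\alpha}$ for $0<\alpha<1$.

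We must also say which second derivatives are estimated. Let $\cE$ be a parallel subbundle of the symmetric $2$-tensors on $X^\circ$ that contains $g$, and let $Du$ be the orthogonal projection of $\nabla^2u$ to $\cE$. Near a singular point of codimension two, $X$ is $\R^{n-2}\times\C_\beta$, and a tensor splits into tangential, mixed and normal blocks. We call $\cE$ {\bf admissible} if, near each such point, all $a\in\cE$ satisfy
\begin{enumerate}[({A}1)]
\item if $\beta>1/2$, the normal block of $a$ is a multiple of the metric;
\item if $\beta>1$, the mixed block of $a$ vanishes.
\end{enumerate}
Thus $\cE=\R g$ is admissible on every $X$, and the bundle of all symmetric tensors is admissible if the cone angles are at most $\pi$. If $X^\circ$ has a parallel orthogonal complex structure and the cone angles are less than $2\pi$, then the holonomy forces the normal planes to be complex. In this case the Hermitian tensors are admissible, and $Du$ is the complex Hessian.

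We state the estimates in terms of bounded families. The word `locally' always refers to all points, singular ones included.

\begin{thm}\label{thm:main1}
Let $\cE$ be admissible, $\Omega\subset X$ open and $q,\kappa>0$. Consider a family of solutions $u\in C^2(\Omega\cap X^\circ)$ of equations
\[
a\cdot\nabla^2u=f,\qquad a\in\cE,\quad a\ge\kappa g .
\]
Suppose that $a$ and $f$ are bounded in $\cZ^q(\Omega)$ and that $u$ is locally uniformly bounded. Unless the $a$'s are parallel, suppose also that each $Du$ is locally bounded, with no uniformity. Then $u$ is bounded in $\cZ^{q+2}(\Omega)$ and $Du$ is bounded in $\cZ^q(\Omega)$.

If $\cE$ is not admissible, some bounded harmonic function on a ball has unbounded $Du$.
\end{thm}

By linearity, this is an a priori inequality. In Section \ref{sec:compare} we derive from it the inequality of \cite{GY}, and Donaldson's inequality for every admissible bundle. The second theorem concerns nonlinear equations. A smooth fibre-preserving map between tensor bundles is called {\bf parallel} if it commutes with parallel transport.

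\begin{thm}\label{thm:main2}
Let $\cE$ be admissible, $\mathcal V$ a tensor bundle and $F:\cE\oplus\mathcal V\to\R$ a parallel map. Consider a family of solutions $u\in C^2(\Omega\cap X^\circ)$ of
\[
F(Du,b)=0,\qquad \partial_1F(Du,b)\ge\kappa g .
\]
Suppose that $b$ is bounded in $\cZ^q(\Omega)$, $u$ is locally uniformly bounded and $\triangle u$ is bounded in $C^\alpha_{loc}(\Omega)$ for some $\alpha\in(0,1)$. Then $u$ is bounded in $\cZ^{q+2}(\Omega)$ and $Du$ is bounded in $\cZ^q(\Omega)$.
\end{thm}

For the application, take \eqref{eqn:product} with $\R^{n-2m}$ a complex vector space and all $\beta_i<1$. For $I\subset\{1,\dots,m\}$, let $\Gamma_I$ be the additive monoid generated by $1$ and the numbers $1/\beta_i-1$, $i\in I$.

\begin{thm}\label{thm:main3}
Let $\varphi$ be bounded near the origin and smooth on $X^\circ$. Suppose that $\omega=\sqrt{-1}\partial\bar\partial\varphi$ is uniformly equivalent to $g$, that $\triangle\varphi$ is H\"older continuous, and that
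\[
\det(\varphi_{j\bar k})=e^{h+\lambda_0\varphi}\prod_{i=1}^m|z_i|^{2\beta_i-2},
\]
where $\lambda_0\in\R$ and $h$ is smooth in the complex coordinates. Then $\varphi$ and $\omega$ lie in $\cZ^q$ for all $q$. Moreover, $\varphi$ is polyhomogeneous on the iterated real blow-up of the sets $\{z_i=0,\ i\in I\}$, and its exponents at the face $I$ lie in $\Gamma_I$.
\end{thm}

Polyhomogeneity is recalled in Section \ref{sec:KE}. In the region $\rho_1\ge\dots\ge\rho_m$, with $t_1=\rho_1$ and $t_j=\rho_j/\rho_{j-1}$, it gives a joint expansion with smooth coefficients,
\begin{equation}\label{eqn:joint}
\varphi\sim\sum_{\gamma,l}\varphi_{\gamma,l}(\theta,\xi)\prod_{j=1}^mt_j^{\gamma_j}(\log t_j)^{l_j},\qquad \gamma_j\in\Gamma_{\{j,\dots,m\}} .
\end{equation}
On a compact K\"ahler manifold, Guenancia and P\u aun \cite[Theorems A and B]{GP} proved that a K\"ahler--Einstein metric with bounded potential and cone angles less than $2\pi$ along a simple normal crossing divisor is uniformly equivalent to the model, and has potentials in Donaldson's $C^{2,\alpha}_\beta$. Hence Theorem \ref{thm:main3} applies to all these metrics.

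Several ideas below are borrowed. Approximation by polynomials goes back to Campanato \cite{Cam} and Caffarelli \cite{Caf}, and the pointwise point of view to Han \cite{Han}. Definition \ref{defn:big} is a recursive form of the definition in \cite{GY}. Liouville theorems for harmonic functions of at most quadratic growth are central in \cite{HS,dBE}. Deriving such a theorem from regularity on the link, in an alternating induction, is the scheme of \cite{EL}. We do not treat singular models with curved links.

The paper is organized as follows. Section \ref{sec:pre} contains preliminaries, and Section \ref{sec:harmonic} studies polynomials and harmonic functions. The spaces $\cZ^q$ are defined in Section \ref{sec:space}. Theorems \ref{thm:main1} and \ref{thm:main2} are proved in Section \ref{sec:schauder} and compared with earlier estimates in Section \ref{sec:compare}. The last section proves Theorem \ref{thm:main3}.

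\section{Preliminaries about polyhedral spaces}\label{sec:pre}

In this section, we fix notations and reduce parallel coefficients to the Laplacian.

\subsection{Notations}
\begin{enumerate}[(i)]
\item We identify a neighborhood of a point of $X$ with a ball about the origin of its tangent cone $Y$. Write $Y=\R^{n-c}\times Y_0$ with $c$ minimal, and call $c$ the {\bf codimension} of the point and of $Y$. Regular points have $c=0$, and $c=1$ does not occur.
\item The {\bf spine} is $S=\R^{n-c}\times\{o\}$, where $o$ is the vertex of $Y_0$. The points of $Y\setminus S$ have codimension less than $c$. All our inductions rest on this.
\item For $y=(\xi,w)\in Y$, let $r$ be the distance to $S$ and $|y|$ the distance to the origin. Balls are denoted by $B_t(x)$, and $B_t=B_t(0)$. The Euler field is $E=\nabla|y|^2/2$.
\item A {\bf field} is a continuous tensor field on the regular part. Pointwise statements refer to the regular part of the set in question. Parallel objects given near the origin are extended to $Y^\circ$ by dilation.
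\item For $x\in S$ and $t>0$, let $\Psi_{x,t}(\xi,w)=(x+t\xi,tw)$. We write $v_{x,t}$ for the pullback of a field $v$ by $\Psi_{x,t}$, normalized to preserve pointwise norms. Thus $D(u_{x,t})=t^2(Du)_{x,t}$, and parallel fields are unchanged.
\item $\Sigma=\{\xi=0,\ r=1/2\}$ is a compact subset of $B_1\setminus S$. Each $y\notin S$ lies in $\Psi_{x,t}(\Sigma)$ for $x=\xi(y)$ and $t=2r(y)$.
\end{enumerate}

\subsection{Basics on the Poisson equation}
The cone $Y$ and its unit sphere are admissible Riemannian polyhedra in the sense of \cite[Chapters 4--6]{EF}. We use the following standard facts.

The singular set has zero capacity. Hence a bounded function with bounded Laplacian on the regular part is a weak solution across the singular set. Harmonic functions are always taken to be locally bounded. The maximum principle holds, and for bounded $f$ there is a solution of $\triangle w=f$ on $B_1$ with $|w|\le\sup|f|$. For some $\eta>0$, we have the De Giorgi--Moser estimate
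\[
\|u\|_{C^\eta(B_{1/2})}\le C\left(\|u\|_{L^2(B_1)}+\|\triangle u\|_{L^\infty(B_1)}\right).
\]

The unit sphere has discrete spectrum. So a bounded harmonic function $h$ on $B_1$ is an orthogonal series of homogeneous harmonic functions, whose degrees form a discrete set. If $H$ is the sum of the terms of degree less than $M$, then orthogonality on $B_{2\lambda}$ and the estimate above give
\begin{equation}\label{eqn:approx}
\sup_{B_\lambda}|h-H|\le C(Y,M)\,\lambda^M\sup_{B_1}|h|,\qquad 0<\lambda\le1/2 .
\end{equation}
In particular, a harmonic function on $Y$ of polynomial growth is a finite sum of homogeneous ones.

\subsection{Parallel coefficients}

\begin{lem}\label{lem:spine}
A parallel vector field $v$ on $Y^\circ$ that is tangent to all strata of codimension two is tangent to $S$.
\end{lem}
\begin{proof}
This is trivial for $c\le2$. For $c\ge3$, we subtract the component along $S$ and suppose, for a contradiction, that $v$ is a unit field on $Y_0^\circ$. By induction, near each point other than $o$, the field $v$ generates translations along the spine of the tangent cone. So a trajectory can leave $Y_0^\circ$ only through $o$.

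Put $\ell=\langle v,E\rangle$. Along the flow, $\dot\ell=1$ and $r^2-\ell^2$ is constant. Hence the flow is complete and isometric on $U=Y_0^\circ\cap\{r>|\ell|\}$. The set $Y_0^\circ\setminus U$, where $v$ is radial, lies in finitely many rays. Thus $Y_0\setminus U$ lies in a polyhedral set of codimension at least two, and $Y_0$ is the completion of $U$. The flow therefore extends to isometries of $Y_0$. They move $o$, because they increase $\ell$. But $o$ is the only point of $Y_0$ of codimension $c$.
\end{proof}

Near a point of $Y$ with tangent cone $Y'$, spine $S'$ and Euler field $E'$, the field $E-E'$ is parallel and tangent to the strata. By Lemma \ref{lem:spine},
\begin{equation}\label{eqn:euler}
E-E'\ \text{ is a constant vector along } S' .
\end{equation}
For a positive parallel section $A$ of an admissible $\cE$ over $Y^\circ$, write $L_Au=A\cdot\nabla^2u=A\cdot Du$.

\begin{lem}\label{lem:frozen}
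Let $\Theta=-\frac12\log A$. There is a diffeomorphism $\Phi(\xi,w)=(e^\Theta\xi,\Phi_0(w))$ of $Y^\circ$ that commutes with dilations and satisfies $L_A(u\circ\Phi)=(\triangle u)\circ\Phi$. The ratios $|\Phi(y)|/|y|$ and $(r\circ\Phi)/r$ are bounded above and below in terms of the eigenvalues of $A$. The bundle $\Phi_*\cE=e^\Theta\cE e^\Theta$ is admissible.
\end{lem}
\begin{proof}
Near a point of codimension two, $A$ has no mixed block. For $\beta>1$ this is (A2), and for $\beta<1$ it holds because $A$ commutes with the holonomy. By Lemma \ref{lem:spine}, at every point of $Y$ the tensors $A$ and $\Theta$ preserve the directions of the spine $S'$, hence also their orthogonal complement.

Let $r'$ be the distance to $S'$. By \eqref{eqn:euler}, the vector field $\Theta E$ satisfies $|(\Theta E)r'|\le|\Theta|r'$. So its trajectories do not reach the singular set in finite time. Having linear growth, it is complete on $Y^\circ$. Let $\Phi$ be its time-one map. In local flat coordinates in which $E$ is the position vector, $\Phi(y)=e^\Theta y$. This gives the stated formulas and bounds. Finally, $e^\Theta Ae^\Theta=g$, and (A1) and (A2) are preserved because $e^\Theta$ has no mixed block and has scalar normal block when $\beta>1/2$.
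\end{proof}

\section{Polynomials and harmonic functions on the tangent cones}\label{sec:harmonic}

The goal of this section is a class of polynomials in which the Poisson equation can be solved, and a proof that $D$ of the solution is again a polynomial.

\subsection{The polynomials}
A field $\phi$ on $Y^\circ$ is {\bf invariant} if $\phi_{x,t}=\phi$ for all $x\in S$ and $t>0$.

\begin{defn}
A {\bf monomial} of degree $|\sigma|+\gamma$ is a field
\[
\xi^\sigma r^\gamma(\log r)^l\phi,
\]
where $\sigma$ is a multi-index, $l\ge0$ is an integer, $\phi$ is bounded and invariant, and either $\gamma>0$, or $\gamma=l=0$ and $\phi$ is parallel. A {\bf polynomial} is a finite sum of monomials. A {\bf type} $\tau$ consists of a finite set of allowed $\gamma$'s, containing $0$, and a bound for $|\sigma|$ and $l$. The polynomials of type $\tau$ form a space $\cP_\tau$, and $\deg\tau$ is their largest degree.
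\end{defn}

For $c=0$ we allow only $\gamma=0$, and obtain the ordinary polynomials. Products of polynomials are polynomials. The space $\cP_\tau$ is preserved by the maps $\Psi_{x,t}$ and, for functions, by $\Phi$. Since the functions $\xi^\sigma r^\gamma(\log r)^l$ are linearly independent on any open set, we have two further properties.

(P1) If $P\in\cP_\tau$ satisfies $|P|\le1$ whenever $(\xi,r)$ lies in a given nonempty open set, then its coefficients $\phi$ are bounded by a constant depending only on $\tau$ and that set.

(P2) For $P\in\cP_\tau$, there is a finite sum
\begin{equation}\label{eqn:P2}
P_{x,\lambda}=\sum_{\sigma,\mu,l}x^\sigma\lambda^\mu(\log\lambda)^lP^{\sigma\mu l},
\end{equation}
in which $P^{\sigma\mu l}\in\cP_\tau$ has only monomials of degree $\mu$, and $l=0$ if $\mu=0$. Each $P^{\sigma\mu l}$ is a finite linear combination, depending only on $\tau$, of fields $P_{x_j,\lambda_j}$ with $|x_j|+\lambda_j<1$.

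\begin{lem}\label{lem:solve}
Harmonic functions of polynomial growth are polynomials. For each type $\tau$, there are a type $\tau'$ and a linear map $\mathcal I:\cP_\tau\to\cP_{\tau'}$ on functions, which raises degrees by two and satisfies
\[
\triangle\mathcal IG=G,\qquad \sup_{B_1}|\mathcal IG|\le C\sup_{B_1}|G| .
\]
\end{lem}
\begin{proof}
Let $\delta_v$ be the difference operator of the translation by $v\in S$. By the scaled De Giorgi--Moser estimate, $\delta_v$ lowers the order of growth of a harmonic function by $\eta$. By the maximum principle, a fixed power of $\delta_v$ therefore annihilates any harmonic function of given polynomial growth. Such a function is thus an ordinary polynomial in $\xi$.

By (P1), we may assume that all monomials of $G$ have the same degree $\mu$. Then $G=|y|^\mu\hat G(s)$, where $s=\log|y|$ and $\hat G$ is a polynomial in $s$ with coefficients in $L^\infty(\partial B_1)$. For $P=|y|^{\mu+2}p(s)$, the equation $\triangle P=G$ becomes
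\[
p''+(2\mu+n+2)p'+\left(\triangle_{\partial B_1}+(\mu+2)(\mu+n)\right)p=\hat G .
\]
On the orthogonal complement of the kernel of the last operator, we solve from the highest power of $s$ downwards. On the kernel we do the same for $p'$ and integrate, which adds one power of $s$. This defines a weak solution $P=\mathcal IG$. It is continuous and satisfies the bound, by the De Giorgi--Moser estimate.

Since a power of $\delta_v$ annihilates $G$, a higher power annihilates $P$. Hence $P=\sum\xi^\sigma p_\sigma(w)$, where $p_\sigma$ is $r^{\mu+2-|\sigma|}$ times a polynomial in $\log r$ with invariant coefficients. As $p_\sigma$ is continuous on $Y_0$, it vanishes if the exponent is negative and is constant if the exponent is zero. So $P$ is a polynomial. The same reasoning applies to homogeneous harmonic functions.
\end{proof}

By Lemma \ref{lem:frozen}, the solvability on $B_1$, the estimate \eqref{eqn:approx} (for small $\lambda$) and Lemma \ref{lem:solve} also hold for $L_A$. The degrees and types are unchanged, and the constants depend on $A$ only through bounds for its eigenvalues.

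\begin{lem}\label{lem:product}
On the cone \eqref{eqn:product}, every harmonic polynomial is a linear combination of the functions
\begin{equation}\label{eqn:monomials}
\xi^\sigma\prod_i\rho_i^{2j_i+|k_i|/\beta_i}e^{\sqrt{-1}k_i\theta_i},\qquad j_i\ge0,\quad j_i,k_i\in\mathbb Z .
\end{equation}
\end{lem}
\begin{proof}
Let $\mathcal Q$ be their span. The map $P\mapsto\triangle((1-|y|^2)P)$ preserves the part of $\mathcal Q$ of degree at most $\mu$. It is injective by the maximum principle, hence bijective. So each element of $\mathcal Q$ agrees on $\partial B_1$ with a harmonic element of $\mathcal Q$. By Fourier series in the $\theta_i$ and the Weierstrass theorem, $\mathcal Q$ is dense in $L^2(\partial B_1)$. The homogeneous harmonic elements of $\mathcal Q$ therefore exhaust every eigenspace.
\end{proof}

\subsection{The second derivatives of a polynomial}
The next proposition is where admissibility is used in higher codimension. Its hypothesis will be supplied by the induction in Section \ref{sec:schauder}.

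\begin{prop}\label{prop:liouville}
Assume that $Dh$ is locally bounded on $Y\setminus S$ for every harmonic $h$ on $Y$ and every admissible bundle. Let $\cE$ be admissible and $A$ a positive parallel section of $\cE$.

(i) If $P$ is a polynomial of degree at most $2$ and $L_AP$ is constant, then $DP$ is parallel, and $D$ annihilates the part of $P$ of degree less than $2$.

(ii) Let $P\in\cP_\tau$ be $C^2$ on the regular part of $B_1$, with $DP$ locally bounded on $B_1\setminus S$. If $L_AP$ is a polynomial, then $DP$ is a polynomial, of a type depending only on $\tau$.
\end{prop}
\begin{proof}
(i) By Lemma \ref{lem:frozen}, we may take $A=g$. After subtracting a multiple of $|y|^2$, we may take $P$ homogeneous and harmonic. It suffices to show that $DP$ is parallel, since a parallel field of negative degree is zero. Write $P=Q(\xi)+\sum\xi_jp_j(w)+p_0(w)$, with $p_j$ and $p_0$ of positive degree. Then the $p_j$ are harmonic and $\triangle p_0$ is constant. Since $Q$ and $r^2$ have parallel Hessians, two cases remain:
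\[
P=p(w)\ \text{ with }0<\deg p\le2,\qquad P=\xi_jp(w)\ \text{ with }0<\deg p\le1,
\]
where $p$ is homogeneous and harmonic on $Y_0$.

{\bf Step 1: $c=2$.} Here $p=\mathrm{Re}(bz^k)$ has degree $k/\beta$. In the first case, either $\beta=1/2$ and $\nabla^2p$ is parallel, or $\beta>1/2$ and $Dp=0$ by (A1), as $\nabla^2p$ is normal and trace-free. In the second case, $\beta>1$ and $DP=0$ by (A1) and (A2).

{\bf Step 2: a claim for $c\ge3$.} Let $T$ be a field on $Y_0^\circ$ with harmonic components in parallel frames. Suppose that $T$ is homogeneous of degree $\nu\in(2-c,0]$ and bounded on the unit sphere of $Y_0$. We claim that $T$ is parallel.

On that sphere, $T$ satisfies $\triangle T=kT$ with $k=-\nu(\nu+c-2)\ge0$. For a cutoff $\chi$ vanishing near the singular set,
\[
k\int\chi^2|T|^2+\frac12\int\chi^2|\nabla T|^2\le2\int|T|^2|\nabla\chi|^2 .
\]
We let $\chi\to1$ with the right side tending to zero. Thus $T=0$ if $\nu<0$, and $T$ is parallel if $\nu=0$.

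{\bf Step 3: $P=p$ and $c\ge3$.} The claim applies to $T=Dp$, unless $c=3$ and $\deg p\le1$. In this remaining case, let $\cE_0$ be the parallel bundle formed by the trace-free parts of the $Y_0$-blocks of elements of $\cE$. We must show that $\nabla^2p\perp\cE_0$, and may assume $\cE_0\ne0$.

The singular set of $Y_0$ consists of edges issuing from $o$. If no edge has $\beta>1$, put $\mathcal N=TY_0^\circ$. Otherwise, near such an edge with unit tangent $e$, (A1) and (A2) show that $\cE_0$ is spanned by $3e\otimes e-g_{Y_0}$. The simple eigenline of $\cE_0$ is then a parallel line bundle $\mathcal N$ on $Y_0^\circ$, tangent to every edge with $\beta>1$.

In both situations, the $\mathcal N$-component $T$ of $\nabla p$ is bounded on the unit sphere. Indeed, at an edge point $x$, \eqref{eqn:approx} gives $|p-H_x|\le Cd(x,\cdot)$ with $H_x$ a harmonic polynomial of degree less than $1$. This $H_x$ is constant along the edge, and is constant if $\beta<1$. The interior gradient estimate bounds $\nabla(p-H_x)$ at the points that project to $x$, which proves the assertion. Since $T$ has degree in $(-1,0]$, it is parallel by Step 2. Hence $\nabla^2p(\mathcal N,\cdot)=0$. Together with $\triangle p=0$, this gives $\nabla^2p\perp\cE_0$.

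{\bf Step 4: $P=\xi_jp$ and $c\ge3$.} By Step 3, $Dp=0$. So $DP$ is the projection of $d\xi_j\otimes dp+dp\otimes d\xi_j$. It is independent of $\xi$ and has degree in $(-1,0]$, and Step 2 applies.

(ii) By (P2), each $DP^{\sigma\mu l}$ is bounded on $\Sigma$, and
\[
(DP)_{x,\lambda}=\sum x^\sigma\lambda^{\mu-2}(\log\lambda)^lDP^{\sigma\mu l} .
\]
Restricting to $\Sigma$, we see that the terms with $\mu>2$ contribute a polynomial to $DP$. Those with $\mu\le2$ add up to $(DP')_{0,\lambda}$, where $P'$ is the part of $P_{x,1}$ of degree at most $2$. Comparing degrees shows that $L_AP'$ is constant, so $DP'$ is parallel by (i). As $x$ is arbitrary, these terms contribute a polynomial in $\xi$ with parallel coefficients.
\end{proof}

\section{Generalized H\"older spaces}\label{sec:space}

In this section, we define $\cZ^q$ and prove the three lemmas about it that the Schauder estimates require.

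\subsection{The definition}
The following notation and definition are made together, by induction on the codimension. For a family of fields $v$ on $B_1\subset Y$ and positive numbers $\varrho$, we write
\[
v=O_q(\varrho)
\]
if the fields $v/\varrho$ are uniformly bounded on $B_1$ and form a bounded family in $\cZ^q(B_1\setminus S)$. The family is understood to range over all parameters present. The symbol $O_0(\varrho)$ requires only the uniform bound.

\begin{defn}\label{defn:big}
Let $q>0$. A family of fields $v$ on $\Omega$ is {\bf bounded in $\cZ^q(\Omega)$} if, at each point of $\Omega$ with tangent cone $Y$, there are $\delta\in(0,1]$ and a type $\tau$ such that

(H1) the fields $v$ are uniformly bounded on $B_{2\delta}$;

(H2) for each $v$, each $x\in S\cap B_\delta$ and $0<t\le\delta$, there is $P_{x,t}\in\cP_\tau$ with
\[
v_{x,t}=P_{x,t}+O_q(t^q).
\]
A field lies in $\cZ^q(\Omega)$ if it forms a bounded family by itself.
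\end{defn}

At a regular point, $B_1\setminus S$ is empty. Then (H2) is the classical characterization of the H\"older--Zygmund class of order $q$; see \cite{Cam,Kra}. We use the following elementary properties freely.

\begin{enumerate}[(a)]
\item Bounded families are stable under finite unions, sums, and series $\sum c_kv_k$ with $\sum|c_k|\le1$. A family bounded in $\cZ^q$ is bounded in $\cZ^{q'}$ for $q'<q$. Functions bounded in $C^\alpha_{loc}$, $0<\alpha<1$, are bounded in $\cZ^\alpha$. All this follows by induction, using (P1) for the series and $P_{x,t}=v(x)$ for the last statement.
\item Pullback by a compact set of maps $\Psi_{x,t}$, all sending $\Omega'$ into $\Omega\subset Y$, takes bounded families on $\Omega$ to bounded families on $\Omega'$. Indeed, by \eqref{eqn:euler}, a map $\Psi_{x,t}$ close to the identity has the same form in the tangent cone at any given point. Locally, therefore, the new rescalings are among the old ones.
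\item For a bounded family, (H2) holds with any $\delta\le1$ such that $B_{3\delta}\subset Y$ is identified with a ball in $\Omega$, and $v_{x,\delta}=O_q(1)$. To see this, cover $S\cap\overline{B_\delta}$ by finitely many neighborhoods, and for $t$ bounded below take $P_{x,t}=0$ and use (b).
\item If $P\in\cP_\tau$ and $P=O_q(1)$, then $P^{\sigma\mu l}=O_q(1)$, by (P2) and (b).
\end{enumerate}

\subsection{Taylor polynomials and compositions}
The first lemma says that the polynomial can be chosen independently of the scale, except at resonant orders.

\begin{lem}\label{lem:taylor}
Let $q\ge0$ and $\mu>0$. Suppose that $v=O_q(1)$ and $v_{0,t}=P_t+O_q(t^\mu)$ for $0<t\le1$, where $P_t\in\cP_\tau$ has no monomial of degree $\mu$. Let $\pi$ be the truncation to degrees less than $\mu$. Then $T=\lim_k(\pi P_{2^{-k}})_{0,2^k}$ exists, and
\[
T=O_q(1),\qquad v_{0,t}=T_{0,t}+O_q(t^\mu).
\]
\end{lem}
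\begin{proof}
Put $t_k=2^{-k}$, $Q_0=P_1$ and $Q_k=P_{t_k}-(P_{t_{k-1}})_{0,1/2}$. Then $Q_k=O_q(t_k^\mu)$. By (d) and \eqref{eqn:P2}, there is $\eps>0$ such that
\[
(\pi Q_k)_{0,\lambda}=O_q(t_k^\mu\lambda^{\mu-\eps})\ \ (\lambda\ge1),\qquad
(Q_k-\pi Q_k)_{0,\lambda}=O_q(t_k^\mu\lambda^{\mu+\eps})\ \ (\lambda\le1).
\]
Hence $T=\sum_k(\pi Q_k)_{0,1/t_k}$ converges and is $O_q(1)$. Moreover,
\[
P_{t_j}-T_{0,t_j}=\sum_{k\le j}(Q_k-\pi Q_k)_{0,t_j/t_k}-\sum_{k>j}(\pi Q_k)_{0,t_j/t_k}=O_q(t_j^\mu).
\]
The remaining values of $t$ follow from (b).
\end{proof}

Apply this to $v_{x,\delta}$, with $\mu=\eps\le q$ smaller than all positive degrees of $\tau$. We find that a bounded family in $\cZ^q$ satisfies
\begin{equation}\label{eqn:value}
v_{x,t}=v(x)+O_q(t^\eps),
\end{equation}
where the $v(x)$ are uniformly bounded parallel fields. The second lemma recovers bounds up to the spine from bounds away from it.

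\begin{lem}\label{lem:sup}
Let $c>0$, $s>0$ and $P_{x,t}\in\cP_\tau$. Suppose that $|v_{x,t}-P_{x,t}|\le t^s$ on
\[
W=\{|\xi|\le1/2,\ 1/8\le r\le1/2\}
\]
for all $x\in S\cap B_\delta$ and $t\le\delta$. Then $|v_{x,t}-P_{x,t}|\le Ct^s$ on $B_1$ for all $x\in S\cap B_{\delta/2}$ and $t\le\delta/2$.
\end{lem}
\begin{proof}
Let $\hat P_{x,t}$ be the pushforward of $P_{x,t}$ by $\Psi_{x,t}$. If $|x-x'|\le t/8$ and $t/2\le t'\le t$, then both $\hat P_{x,t}$ and $\hat P_{x',t'}$ are within $t^s$ of $v$ on $\{|\xi-x|\le t/8,\ t/8\le r\le t/4\}$. By (P1), they differ by at most $Ct^s$ on $B_{2t}(x)$.

Given $y\in B_t(x)$, let $x'=\xi(y)$, and choose $t'=2^{-k}t$ with $k\ge-1$ and $t'/4\le r(y)\le t'/2$. Then $|v-\hat P_{x',t'}|\le(t')^s$ at $y$. We pass from $(x,t)$ to $(x',t)$ in eight steps, and then to $(x',t')$ in dyadic steps. The errors at $y$ add up to at most $Ct^s$.
\end{proof}

\begin{lem}\label{lem:compose}
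Let $F$ be a parallel map.

(i) $F$ takes bounded families in $\cZ^q$ to bounded families in $\cZ^q$.

(ii) Suppose that \eqref{eqn:value} holds and that $v_{x,t}=P_{x,t}+O_q(t^s)$, with $s\ge\eps$ and $P_{x,t}\in\cP_\tau$. Then there are polynomials $Q_{x,t}$ of a fixed type with
\[
F(v_{x,t})-F'(v(x))v_{x,t}=Q_{x,t}+O_q(t^{s+\eps}).
\]
\end{lem}
\begin{proof}
Assume (i) in codimension less than $c$. On a cone of codimension $c$, we may then multiply $O_q$ terms and apply parallel maps to $O_q(1)$ terms. Choose $k\ge2$ with $k\eps\ge s+\eps$, and put $w=v_{x,t}-v(x)$. Taylor's formula reads
\[
F(v_{x,t})=F(v(x))+F'(v(x))w+N(w)+F_k(v(x),w)\,w^{\otimes k}.
\]
Here $F_k$ is a parallel map, and $N$ collects the terms of orders $2,\dots,k-1$, whose coefficients are bounded and parallel. The last term is $O_q(t^{s+\eps})$. Both $w$ and $\tilde P=P_{x,t}-v(x)$ are $O_q(t^\eps)$, and their difference is $O_q(t^s)$. Hence $N(w)=N(\tilde P)+O_q(t^{s+\eps})$, where $N(\tilde P)$ is a polynomial. This proves (ii), and taking $s=q$ proves (i) in codimension $c$.
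\end{proof}

\section{Schauder estimates}\label{sec:schauder}

We now prove Theorems \ref{thm:main1} and \ref{thm:main2}. Each proof is an induction on the codimension, carried out for all polyhedral spaces and all admissible bundles at once. The key step is the following pointwise estimate, which holds for every $s>0$.

\begin{lem}\label{lem:key}
Let $A$ be a parallel section of an admissible bundle, with $\kappa g\le A\le\kappa^{-1}g$. Suppose that $L_Au=f$ and $|u|,|f|\le1$ on $B_1\subset Y$. Suppose that for $0<t\le1$ there is $G_t\in\cP_\tau$ with $|f_{0,t}-G_t|\le t^s$ on $B_1$. Then there are $L_A$-harmonic polynomials $H_t$, of degree at most $2+\max\{s,\deg\tau\}$, such that $P_t=t^2\mathcal IG_t+H_t$ satisfies
\[
|u_{0,t}-P_t|\le C(Y,\kappa,s,\tau)\,t^{s+2}\quad\text{on }B_1 .
\]
\end{lem}

\subsection{Proof of Lemma \ref{lem:key}}
Let $\mathcal H$ be the finite-dimensional space of $L_A$-harmonic polynomials of the stated degrees. Let $M>s+2$ be the next degree of a harmonic polynomial. The quantity
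\[
e(t)=\min_{H\in\mathcal H}\sup_{B_1}|u_{0,t}-t^2\mathcal IG_t-H|
\]
is bounded. For a minimizing $H$, write $u_{0,t}-t^2\mathcal IG_t-H=w+h$, where $L_Aw=t^2(f_{0,t}-G_t)$, $|w|\le Ct^{s+2}$ and $L_Ah=0$. By \eqref{eqn:approx}, on $B_\lambda$ the function $h$ is within $C\lambda^M(e(t)+t^{s+2})$ of an element of $\mathcal H$. Next,
\[
(t^2\mathcal IG_t)_{0,\lambda}-(\lambda t)^2\mathcal IG_{\lambda t}\equiv(\lambda t)^2\mathcal I\left((G_t)_{0,\lambda}-G_{\lambda t}\right)\pmod{\mathcal H},
\]
and the right side is at most $Ct^{s+2}$ on $B_1$. Hence
\[
e(\lambda t)\le C\lambda^Me(t)+Ct^{s+2}.
\]
We fix $\lambda$ with $C\lambda^M\le\lambda^{s+2}/2$ and iterate. \qed

\subsection{Proof of Theorem \ref{thm:main1} for parallel coefficients}
Fix a tangent cone $Y$ of codimension $c$. In each of our inductions, we already know that near the origin
\begin{equation}\label{eqn:off}
u\text{ is uniformly bounded, and off } S,\ u \text{ and } Du \text{ are bounded in }\cZ^{q+2}\text{ and }\cZ^q .
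\end{equation}
Below, $x\in S\cap B_\delta$ and $0<t\le\delta$, where $\delta$ may be decreased finitely many times.

\begin{prop}\label{prop:gain}
Assume \eqref{eqn:off}, and assume Theorem \ref{thm:main1} for parallel coefficients in codimension less than $c$. Let $A_x$ be parallel sections of $\cE$ with $\kappa g\le A_x\le\kappa^{-1}g$. Suppose that the functions $L_{A_x}u$ are uniformly bounded near the origin and that, for some $s>0$,
\[
(L_{A_x}u)_{x,t}=G_{x,t}+O_q(t^s),\qquad G_{x,t}\in\cP_\tau .
\]
Then $Du$ is uniformly bounded near the origin, and there are polynomials $P_{x,t}$ and $Q_{x,t}$ of a fixed type with $L_{A_x}P_{x,t}=t^2G_{x,t}$ and
\begin{equation}\label{eqn:gain}
u_{x,t}=P_{x,t}+O_{q+2}(t^{s+2}),\qquad (Du)_{x,t}=Q_{x,t}+O_q(t^s).
\end{equation}
If $c>0$, we may take $Q_{x,t}=t^{-2}DP_{x,t}$.
\end{prop}
\begin{proof}
Lemma \ref{lem:key}, applied to a fixed multiple of $u_{x,\delta}$, gives $P_{x,t}$ such that
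\[
R=t^{-s-2}(u_{x,t}-P_{x,t})
\]
is uniformly bounded on $B_1$. If $c=0$, this says that $u$ is bounded in the H\"older--Zygmund class of order $s+2$. Then $Du$ is bounded in the class of order $s$, and we are done.

Let $c>0$. We have $L_{A_x}R=O_q(1)$, so $R$ is $C^2$ on the regular part. By the induction hypothesis, $R$ and $DR$ are bounded in $\cZ^{q+2}(B_1\setminus S)$ and $\cZ^q(B_1\setminus S)$. With \eqref{eqn:off}, this shows that $DP_{x,t}$ is locally bounded on $B_1\setminus S$. The induction hypothesis also supplies the assumption of Proposition \ref{prop:liouville}. Hence $Q_{x,t}=t^{-2}DP_{x,t}$ is a polynomial of fixed type. Since $(Du)_{x,t}-Q_{x,t}=t^sDR$, Lemma \ref{lem:sup} completes the proof of \eqref{eqn:gain}. Finally, $Q_{0,\delta}$ is uniformly bounded by \eqref{eqn:off} and (P1), and therefore so is $Du$ on $B_\delta$.
\end{proof}

Taking $A_x=a$ and $s=q$ proves the estimate of Theorem \ref{thm:main1} for parallel coefficients. From now on, Propositions \ref{prop:liouville} and \ref{prop:gain} are available in every codimension.

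For the last assertion of the theorem, consider $h=\mathrm{Re}(bz)$ on $\R^{n-2}\times\C_\beta$, with $\beta\ne1$. Along a ray normal to the spine, $\nabla^2h$ is $r^{1/\beta-2}$ times a trace-free normal tensor, which we can prescribe by choosing $b$. So if (A1) fails, some $Dh$ is unbounded. Similarly, on $\{\xi=0\}$, the Hessian of $\xi_jh$ is $r^{1/\beta-1}$ times a mixed tensor, and such tensors span the mixed blocks. So if (A2) fails, some $D(\xi_jh)$ is unbounded.

\subsection{Proof of Theorem \ref{thm:main1} for variable coefficients}
The next lemma serves both theorems, since the linear equation is of the form $F(Du,b)=0$ with $b=(a,f)$.

\begin{lem}\label{lem:boot}
Suppose that $F(Du,b)=0$, that $\partial_1F(Du,b)\ge\kappa g$, and that $b$ is bounded in $\cZ^q$. Assume \eqref{eqn:off} and, for some $\eps>0$ and uniformly bounded parallel fields $Du(x)$,
\begin{equation}\label{eqn:start}
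(Du)_{x,t}=Du(x)+O_q(t^\eps).
\end{equation}
Then $u$ and $Du$ satisfy (H1) and (H2) at the origin, with orders $q+2$ and $q$ respectively.
\end{lem}
\begin{proof}
After decreasing $\eps$, we have $\eps\le q$ and \eqref{eqn:value} for $v=(Du,b)$. The fields $A_x=\partial_1F(v(x))$ are parallel, uniformly bounded and at least $\kappa g$. Suppose that $(Du)_{x,t}$ is a polynomial of fixed type plus $O_q(t^s)$, where $\eps\le s\le q$. This holds for $s=\eps$. Since $F(v)=0$, Lemma \ref{lem:compose}(ii) shows that
\[
(L_{A_x}u)_{x,t}+\partial_2F(v(x))\,b_{x,t}
\]
is a polynomial of fixed type plus $O_q(t^{s+\eps})$. By (H2) for $b$, Proposition \ref{prop:gain} applies with $\min\{s+\eps,q\}$ in place of $s$. After finitely many steps we obtain \eqref{eqn:gain} with $s=q$.
\end{proof}

It remains to prove \eqref{eqn:start}. For $c=0$, this is the classical $C^{2,\eps}$ estimate. Let $c>0$. Choose $\delta_0$ and $\eps\in(0,1)$ so that \eqref{eqn:value} holds for $a$ and $f$ when $|x|<\delta_0$ and $t\le\delta_0$, and so that no harmonic polynomial has degree in $(2,2+\eps]$.

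{\bf Step 1.} For $x\in S\cap B_{\delta_0}$ and $\rho\le\delta_0$, put
\[
A=a(x),\qquad \Lambda=1+\rho^{2+\eps}\sup_{B_\rho(x)}|Du|,\qquad U=\Lambda^{-1}u_{x,\rho}.
\]
Since $L_Au=f-(a-A)\cdot Du$, we have $|L_AU-\Lambda^{-1}\rho^2f(x)|\le C|y|^\eps$ on $B_1$. Lemma \ref{lem:key} and Lemma \ref{lem:taylor} (with $q=0$) give a polynomial $T$ of degree at most $2$ with
\[
L_AT=\Lambda^{-1}\rho^2f(x),\qquad |T|\le C,\qquad |U-T|\le C|y|^{2+\eps}\quad\text{on }B_1 .
\]
The field $DT$ is parallel by Proposition \ref{prop:liouville}, and is uniformly bounded by the interior estimate at a regular point.

For $0<\lambda\le1$ and $t=\lambda\rho$, the functions $\tilde U=\lambda^{-2-\eps}(U-T)_{0,\lambda}$ are uniformly bounded and satisfy
\[
a_{x,t}\cdot D\tilde U=\lambda^{-\eps}\left[\Lambda^{-1}\rho^2(f_{x,t}-f(x))-(a_{x,t}-A)\cdot DT\right]=O_q(1).
\]
By the induction hypothesis, uniformly in $x$, $\rho$ and $\lambda$,
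\begin{equation}\label{eqn:step1}
\lambda^{-\eps}\left(\Lambda^{-1}\rho^2(Du)_{x,\lambda\rho}-DT\right)\ \text{ is bounded in }\cZ^q(B_1\setminus S).
\end{equation}

{\bf Step 2.} We show that $Du$ is uniformly bounded. For $\delta\le\delta_0/2$, let
\[
K=\sup_{y\in B_\delta}(\delta-|y|)^2|Du(y)|,
\]
which is finite for each $u$. Fix a regular $y\in B_\delta$, and let $x=\xi(y)$, $t=2r(y)$ and $\rho=(\delta-|y|)/2$. The induction hypothesis, applied to the family $u_{x,t}$ on $\Sigma$, gives $t^2|Du(y)|\le C$. So $\rho^2|Du(y)|\le C$ if $t\ge\rho$.

If $t<\rho$, we note that $B_\rho(x)\subset B_{\delta-\rho}$, so that $\Lambda\le1+\delta^\eps K$. Then \eqref{eqn:step1} on $\Sigma$ gives $\rho^2|Du(y)|\le C\Lambda$. Altogether $K\le C(1+\delta^\eps K)$, with $C$ independent of $\delta$. For small $\delta$, it follows that $K\le2C$.

{\bf Step 3.} Now fix a small $\rho$, so that $\Lambda\le C$ for $x$ near the origin, and put $T_x=\Lambda T_{0,1/\rho}$. By \eqref{eqn:step1} and Lemma \ref{lem:sup},
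\begin{equation}\label{eqn:quadratic}
u_{x,t}=(T_x)_{0,t}+O_0(t^{2+\eps}),\qquad (Du)_{x,t}=DT_x+O_q(t^\eps).
\end{equation}
This is \eqref{eqn:start}, and Theorem \ref{thm:main1} is proved. \qed

\subsection{Proof of Theorem \ref{thm:main2}}
Again it suffices to prove \eqref{eqn:start}, and for $c=0$ this is the classical estimate for $\triangle u\in C^\alpha$. Let $c>0$. We apply the previous subsection with $a=g$, $f=\triangle u$ and order $\alpha$. This gives \eqref{eqn:quadratic} with $O_\alpha$ in place of $O_q$. We decrease $\eps$ so that \eqref{eqn:value} holds for $b$.

Let $T_x'$ be the part of $T_x$ of degree less than $2$, so that $DT'_x=0$. The functions $U=t^{-2}(u_{x,t}-(T_x')_{0,t})$ are uniformly bounded and solve $F(DU,b_{x,t})=0$. Also, $\triangle U=(\triangle u)_{x,t}$ is bounded in $C^\alpha$. By the induction hypothesis, $(Du)_{x,t}=O_q(1)$.

Put $v=(Du,b)$ and $v(x)=(DT_x,b(x))$. By continuity, $F(v(x))=0$ and $\partial_1F(v(x))\ge\kappa g$. Therefore
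\[
\tilde a\cdot\left((Du)_{x,t}-DT_x\right)=-\tilde b\cdot(b_{x,t}-b(x)),
\]
where $(\tilde a,\tilde b)$ is the average of $F'$ on the segment from $v(x)$ to $v_{x,t}$. By Lemma \ref{lem:compose}, $\tilde a$ and $\tilde b$ are $O_q(1)$, so the right side is $O_q(t^\eps)$. For small $t$, we have $\tilde a\ge\kappa g/2$. We can thus apply Theorem \ref{thm:main1} on $B_1\setminus S$ to $t^{-2-\eps}(u_{x,t}-(T_x)_{0,t})$. Together with the uniform bound already known on $B_1$, this gives \eqref{eqn:start}. \qed

\section{Comparison with earlier estimates}\label{sec:compare}

\subsection{The estimate of Gui and Yin}
Let $X=\R^{n-2}\times\C_\beta$ and $q=k+\alpha\notin\mathcal D$. The $\mathcal T$-polynomials of \cite{GY} are spanned by $\xi^\sigma r^{2j+i/\beta}e^{\sqrt{-1}l\theta}$, where $i,j\ge0$ and $i-|l|$ is even and nonnegative. Away from $S$, the $\mathcal U^q$ norm is the $C^{k,\alpha}$ norm. Near $S$, it bounds $\mathcal T$-polynomials $P_x$ of degree less than $q$, and bounds the remainder $t^{-q}(v_{x,t}-(P_x)_{0,t})$ in $C^0(B_1)$ and in $C^{k,\alpha}$ near $\Sigma$.

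The $C^{k,\alpha}$ bound extends to compact subsets of $B_1\setminus S$. Indeed, at scale $t$, the polynomials attached to two points of $S$ at distance at most $t$ differ by $O(t^q)$ in $C^0$, hence in every $C^j$ norm away from $S$. So, after shrinking the domain, a bounded set of $\mathcal U^q$ is the same as a bounded family in $\cZ^q$ for which $P_{x,t}=(P_x)_{0,t}$ with such $P_x$.

Now let $f$ and $u$ range over the unit balls of $\mathcal U^q(B_2)$ and $C^0(B_2)$, with $\triangle u=f$. Proposition \ref{prop:gain} gives $P_{x,t}$ whose Laplacian is a $\mathcal T$-polynomial. Every $\mathcal T$-polynomial is the Laplacian of another \cite[Section 6.1, (P4)]{GY}, and harmonic polynomials are $\mathcal T$-polynomials by Lemma \ref{lem:product}. Hence $P_{x,t}$ is a $\mathcal T$-polynomial. If $q+2\notin\mathcal D$, Lemma \ref{lem:taylor} removes its dependence on $t$. We recover the main theorem of \cite{GY},
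\[
\|u\|_{\mathcal U^{q+2}(B_1)}\le C\left(\|u\|_{C^0(B_2)}+\|f\|_{\mathcal U^q(B_2)}\right).
\]

\subsection{Donaldson's estimate}
For a field $v$ on $\Omega$, let $[v]_{\alpha,\Omega}$ be the least constant with the following property. Along any path of length $\ell$ in $\Omega\cap X^\circ$, the end values of $v$, compared by parallel transport, differ by at most $[v]_{\alpha,\Omega}\ell^\alpha$.

\begin{cor}\label{cor:donaldson}
Let $\cE$ be admissible and $0<\alpha<1$. Suppose that, on the tangent cones of $\Omega$, every homogeneous harmonic function $h$ of degree in $(2,2+\alpha]$ has $Dh=0$. Then, for $\Omega'\Subset\Omega$ and bounded $u$ with $\triangle u\in C^\alpha(\Omega)$,
\[
\sup_{\Omega'}|Du|+[Du]_{\alpha,\Omega'}\le C\left(\|u\|_{C^0(\Omega)}+\|\triangle u\|_{C^\alpha(\Omega)}\right).
\]
\end{cor}
\begin{proof}
Normalize the bracket on the right to be $1$. Theorem \ref{thm:main1} bounds $Du$, so only short paths matter. We argue by induction on $c$, the case $c=0$ being classical. Apply Proposition \ref{prop:gain} with $s=q=\alpha$ and the constant $G_{x,t}=\triangle u(x)$. By Lemma \ref{lem:key}, $P_{x,t}$ is a multiple of $|y|^2$ plus a harmonic polynomial of degree at most $2+\alpha$. So $Q_{x,t}$ is parallel.

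Consider a path of length $\ell$ starting at $y$, and let $x=\xi(y)$. If $\ell\ge r(y)/4$, the path lies in $B_{6\ell}(x)$, and we use \eqref{eqn:gain} with $t=6\ell$. Otherwise, take $t=2r(y)$, so that the rescaled path stays within $1/8$ of $\Sigma$. We then apply the induction hypothesis to $t^{-2-\alpha}(u_{x,t}-P_{x,t})$, whose Laplacian is bounded in $C^\alpha$.
\end{proof}

If $\Omega$ is relatively compact, it has finitely many tangent cones, and the hypothesis holds for small $\alpha$. In particular, the complex Hessian estimate holds on every polyhedral K\"ahler manifold with cone angles less than $2\pi$. The full Hessian is estimated when the angles are at most $\pi$. This covers the doubles of the Euclidean polyhedral cones in \cite{EL}.

On \eqref{eqn:product} with $\beta_i<1$, let $\cE$ consist of the tensors whose block on each cone factor is scalar. The function \eqref{eqn:monomials} has degree
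\begin{equation}\label{eqn:degree}
J+\sum_i|k_i|(1/\beta_i-1),\qquad J=|\sigma|+\sum_i(2j_i+|k_i|),
\end{equation}
and $D$ annihilates it if $J\le1$. So the corollary holds for $\alpha<\min_i\{1,1/\beta_i-1\}$, which is the range of \cite{Don,GS,dBE}.

\section{Expansion of conical K\"ahler--Einstein metrics}\label{sec:KE}

In this section, $X$ is given by \eqref{eqn:product}. We first show that regularity of all orders implies polyhomogeneity, and then prove Theorem \ref{thm:main3}.

\subsection{Polyhomogeneity}
Let $S_I$ be the stratum on which $\rho_i=0$ exactly for $i\in I$. For $I\neq\emptyset$, put
\[
E_I=\sum_{i\in I}\rho_i\partial_{\rho_i},\qquad
\varepsilon_I=\frac{(\sum_{i\in I}\rho_i^2)^{1/2}}{\min\{1,\rho_j:j\notin I\}} .
\]
We write $Z$ for any product of the commuting fields $\rho_i\partial_{\rho_i}$, $\partial_{\theta_i}$ and $\partial_{\xi_k}$. A function $v$ is {\bf polyhomogeneous} if, near each point,
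\begin{enumerate}[({C}1)]
\item every $Zv$ is bounded;
\item for each $I$ and $N$, there is a nonzero ordinary polynomial $p$ such that $|Zp(E_I)v|\le C_Z\,\varepsilon_I^N$ for every $Z$.
\end{enumerate}
The roots of $p$ are the exponents at the face $I$. This is the usual characterization of polyhomogeneity on a manifold with corners \cite{Mel}, here the iterated blow-up. In the coordinates of \eqref{eqn:joint}, with $I=\{j,\dots,m\}$, we have $E_I=t_j\partial_{t_j}$, and $\varepsilon_I$ is comparable to $t_j$. Integrating the Euler equations (C2) one variable at a time gives \eqref{eqn:joint}.

\begin{prop}\label{prop:phg}
A family of functions bounded in $\cZ^q$ for every $q$ satisfies (C1) and (C2) uniformly. The roots of $p$ can be taken among the degrees that occur in its Taylor polynomials at points of $S_I$.
\end{prop}
\begin{proof}
We work near a point of $S_{I_0}$, by induction on $|I_0|$. The case $I_0=\emptyset$ is clear. The fields $\rho_j\partial_{\rho_j}$ and $\partial_{\theta_j}$ with $j\notin I_0$ are smooth fields on the spine. If $I\not\subset I_0$, then $\varepsilon_I$ is bounded below, and (C2) follows from (C1). So we may replace $X$ by the tangent cone, and assume that $I_0=\{1,\dots,m\}$.

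For all $\mu$ outside a countable set, Lemma \ref{lem:taylor} gives polynomials $T_x$ of degree less than $\mu$ with
\[
T_x=O_q(1),\qquad v_{x,t}=(T_x)_{0,t}+t^\mu R,\qquad R=O_q(1)
\]
for every $q$. Here $T_x$ is unique, hence independent of $q$, and so is $\delta$ by property (c).

For (C1), write $Z=Z'\partial_\xi^\sigma$ with $Z'$ invariant under all $\Psi_{x,t}$, and take $\mu\ge|\sigma|$. Then
\[
(Zv)_{x,t}=Z'\left((\partial_\xi^\sigma T_x)_{0,t}\right)+t^{\mu-|\sigma|}ZR .
\]
By (d) and \eqref{eqn:P2}, $(\partial_\xi^\sigma T_x)_{0,t}=O_q(1)$. By induction, both terms are uniformly bounded on $\Sigma$, which proves (C1).

For (C2) with $I\ne I_0$, apply the induction hypothesis on $\Sigma$ to the family $v_{x,t}=O_q(1)$, using the product of the polynomials $p$ from a finite cover. Since $E_I$ and $\varepsilon_I$ are invariant under $\Psi_{x,t}$, this gives $|p(E_I)v|\le C\varepsilon_I^{N+1}$. For $I=I_0$, take $\mu\ge N+1$, and choose $p$ so that $p(E_I)$ annihilates the monomials of all $T_x$ that do not contain $\xi$. On $\Sigma$ we then have $p(E_I)v_{x,t}=t^\mu p(E_I)R$, which gives the same bound. Finally, we interpolate between this bound and (C1), on unit balls in the coordinates $(\log\rho_i,\theta_i,\xi)$. This yields (C2) for every $Z$.
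\end{proof}

\subsection{Proof of Theorem \ref{thm:main3}}
Let $\cE$ be the bundle of Hermitian tensors. After adding a constant to $h$, the equation reads
\begin{equation}\label{eqn:MA}
\log\det\nolimits_{\C}D\varphi=h+\lambda_0\varphi .
\end{equation}
The eigenvalues of $D\varphi$ lie in a compact interval of $(0,\infty)$. After multiplication by a unitarily invariant cutoff, the left side is therefore a parallel map, and it is uniformly elliptic along $\varphi$.

The real and imaginary parts of the complex coordinates are harmonic, so they lie in every $\cZ^q$. By Lemma \ref{lem:compose}, so does $h$. Theorem \ref{thm:main1} gives $\varphi\in\cZ^{2+\alpha}$. If $\varphi\in\cZ^q$, then Theorem \ref{thm:main2} with $b=h+\lambda_0\varphi$ gives $\varphi\in\cZ^{q+2}$ and $D\varphi\in\cZ^q$. Hence $\varphi$ and $\omega$ lie in every $\cZ^q$, and $\varphi$ is polyhomogeneous by Proposition \ref{prop:phg}.

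It remains to identify the exponents. At $x\in S_I$, Lemma \ref{lem:taylor} gives an expansion $\varphi\sim\sum\varphi_\mu$, where $\mu$ runs through a discrete set and $\varphi_\mu$ collects the monomials of degree $\mu$. It can be differentiated termwise on the regular part. By \eqref{eqn:value}, $D\varphi_\mu=0$ for $\mu<2$, and $D\varphi_2$ is parallel and positive. Put $A=(D\varphi_2)^{-1}$. We claim, by induction on $\mu$, that
\[
\varphi_\mu\ne0\ \Rightarrow\ \mu\in\Gamma_I,\qquad\qquad D\varphi_\mu\ne0\ \Rightarrow\ \mu-2\in\Gamma_I .
\]

There is nothing to prove if $\mu-2\in\Gamma_I$, so assume the contrary. Expanding \eqref{eqn:MA} expresses $L_A\varphi_\mu$ as a sum of terms of degree $\mu-2$. Each is a term of $h$, a multiple of $\varphi_{\mu-2}$, or a product of factors $D\varphi_\nu$ with $2<\nu<\mu$. The degrees of $h$ lie in $\Gamma_I$, because $h$ is a smooth function of $z_i$, $i\in I$, and of flat coordinates on the spine. By induction, all these terms vanish, and $L_A\varphi_\mu=0$.

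Since $A$ is Hermitian and commutes with the holonomy, it is block diagonal and scalar on each cone factor. So the map $\Phi$ of Lemma \ref{lem:frozen} preserves the span of the functions \eqref{eqn:monomials}. By Lemma \ref{lem:product}, $\varphi_\mu$ is a combination of these functions, of degree $\mu$. As $\mu-2\notin\Gamma_I$, formula \eqref{eqn:degree} shows that each of them has $J\le1$. Hence $D\varphi_\mu=0$, and $\mu\in\Gamma_I$ unless $\varphi_\mu=0$. This proves the claim, and Proposition \ref{prop:phg} then places the exponents in $\Gamma_I$. \qed

\end{document}
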